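# Counterexamples to the dynamical scaling hypothesis for Smoluchowski's coagulation equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dynamical scaling hypothesis predicts that finite-mass solutions of Smoluchowski's equation, with a homogeneous kernel of degree $\lambda<1$, become self-similar. We disprove it for smooth, strictly positive kernels. It fails for $K=(xy)^{-\alpha}$ with $\alpha$ large and monodisperse data, although the self-similar profile of this kernel is unique. It also fails in every degree $\lambda<1$, for a dense set of kernels and open sets of data. In degree zero the kernel can be real-analytic and bounded between two positive constants.

## 1. Introduction

Smoluchowski's equation for a measure $f_t$ on $(0,\infty)$ is

$$\frac{d}{dt}\langle f_t,\psi\rangle=\frac12\iint K\,\Delta\psi\;f_t(dx)f_t(dy),\qquad \Delta\psi=\psi(x+y)-\psi(x)-\psi(y).\tag{1}$$

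The kernel $K(x,y)$ is symmetric and homogeneous of degree $\lambda<1$. Write $M_j(f)=\int x^jf(dx)$. The *mass* in a set $E$ is $\int_Exf(dx)$, and all solutions below have $M_1=1$. Define the mass-preserving dilation $\langle D_\ell f,\psi\rangle=\ell\langle f,\psi(\cdot/\ell)\rangle$.

We say that $f$ **has a scaling limit** if, for some function $\ell(t)>0$, one of the following holds as $t\to\infty$:

- (a) $D_{\ell(t)}f_t$ converges vaguely on $(0,\infty)$ to a nonzero measure.
- (b) For some $a(t)>0$, $a(t)D_{\ell(t)}f_t$ converges weakly to a nonzero finite measure on $(0,\infty)$.

Statement (a) is a weak form of the dynamical scaling hypothesis [6, 13]. Statement (b) is the notion used by Iyer, Leger and Pego [10], who characterize scaling limits for the coagulation equations attached to critical branching processes. Those equations can be solved by the Laplace transform. The central question of the subject is whether self-similarity persists without solvability.

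### Previous results

Menon and Pego [14] proved the hypothesis for the solvable kernels. Cañizo and Throm [3] proved it for small bounded perturbations of the constant kernel.

Self-similar profiles exist for wide classes of kernels [7, 8]. Throm [17] proved their uniqueness for $K=2+\varepsilon W$, with $\varepsilon$ small, $W\le(x/y)^\beta+(y/x)^\beta$ and $\beta<1$ (assuming a matching lower bound if $\beta\ge1/2$). Laurençot [11] proved uniqueness for the kernels $(xy)^{-\alpha}$, $\alpha>0$, introduced in [5], and left convergence open.

Non-convergence was known for infinite-mass data [15], and for the degenerate diagonal kernel, under which only clusters of identical size interact [12]. Formal and numerical evidence of oscillations exists in degree one [9], and for equations with a source and a sink [1]. To my knowledge, no finite-mass counterexample with a strictly positive kernel of degree $\lambda<1$ was known.

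### New results

**Theorem 1.** There are $\alpha_0,c>0$ with the following property. Let $K=(xy)^{-\alpha}$ with $\alpha\ge\alpha_0$. Let $f_0$ have unit mass and support in $[1-2^{-\alpha},1+2^{-\alpha}]$, for example $f_0=\delta_1$. Then $f$ has no scaling limit.

More precisely, put $I=[1-1/\alpha,1+1/\alpha]$. There are sizes $\ell_n$ with $|\ell_{n+1}/\ell_n-2|\le2^{-\alpha/3}$, and times $t_n,t_n'\to\infty$, such that:

- at time $t_n'$, the mass in $\ell_nI$ is at least $1-c/2$;
- at time $t_n$, each of $\ell_nI$ and $2\ell_nI$ has mass at least $c$.

For the second theorem fix $\lambda<1$, $b\in(\max(\lambda,0),1)$, $\gamma\in(0,1]$ and $\Gamma\ge7$. For a large parameter $Y$ put

$$R=Y^{1+\gamma},\qquad A=Y^{-7}R^{8-\lambda},\qquad S=\Big(\frac A{16\Gamma}\Big)^{1/(1-\lambda)},\qquad k=8-\lambda .$$

Let $\mathcal K_Y$ be the set of symmetric $C^1$ kernels of degree $\lambda$ such that, for $\rho\ge1$,

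$$\Gamma^{-1}\le\frac{K(\rho,1)}{\min\{\rho^b+Y^{-7}\rho^8,\;A\rho^\lambda\}}\le\Gamma,\tag{H1}$$

$$|\rho\,\partial_\rho\log K(\rho,1)|\le\Gamma,\qquad\text{and}\qquad \rho\,\partial_\rho\log K(\rho,1)\ge7\ \text{ on }\Big[\frac Y{\log Y},\,Y\log Y\Big].\tag{H2}$$

Each such kernel lies between two positive multiples of $(x+y)^\lambda$.

**Theorem 2.** There is $p=p(\lambda,\gamma)$ such that for every $B$ there are $C,Y_0$ with the following property. If $Y\ge Y_0$, $K\in\mathcal K_Y$, $M_1(f_0)=1$ and $M_{-k}(f_0)+M_p(f_0)\le B$, then $f$ has no scaling limit.

More precisely, put $I(s)=[s/C,Cs]$. There are $t_n,s_n\to\infty$, with $(1-\lambda)t_n\le s_n^{1-\lambda}\le(2-\lambda)t_n$, such that:

1. At time $t_n$, each of $I(s_n)$ and $I(Ss_n)$ has mass at least $0.49$.
2. At time $t_n'=t_n+s_n^{1-\lambda}\log^2Y$, the interval $I(Ss_n)$ has mass at least $0.99$.
3. The rescaled number of clusters oscillates:
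$$\limsup_{t\to\infty}t^{\frac1{1-\lambda}}M_0(f_t)\ge\frac1C,\qquad \liminf_{t\to\infty}t^{\frac1{1-\lambda}}M_0(f_t)\le\frac{C(\log Y)^{2/(1-\lambda)}}S .$$

**Corollary 3.** Let $f_0$ have unit mass and finite moments of all real orders. For example, $f_0$ may be monodisperse or log-normal.

1. Let $K^\flat$ be any smooth positive kernel of degree $\lambda<1$, and let $\rho_0>1$. There is a smooth positive kernel of degree $\lambda$, equal to $K^\flat$ when $1/\rho_0\le x/y\le\rho_0$, for which $f$ has no scaling limit.
2. For all $\beta>1$ and $\varepsilon>0$ there is a bounded real-analytic kernel of degree zero, with $2\le K\le2+\varepsilon((x/y)^\beta+(y/x)^\beta)$, for which $f$ has no scaling limit.
3. For these kernels, (1) has a continuum of unit-mass solutions on $t>0$ that are not self-similar and satisfy $xf_t\to\delta_0$ as $t\downarrow0$.

Part 3 contrasts with the solvable setting of [10], where this initial condition selects a single fundamental solution.

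The thresholds $\alpha_0$ and $Y_0$ are not computed. The results do not decide the hypothesis for Smoluchowski's Brownian kernel itself, or the uniqueness of profiles in general.

## 2. Preliminaries

For the kernels and data above, (1) has a unique global mass-conserving solution [16, Theorem 2.1]. In Theorem 1 the kernel is bounded on the sizes that occur.

In Theorem 2, the usual truncations show that $M_{-k}$ is nonincreasing and $M_p$ is locally bounded. Hence $t\mapsto f_t$ is $C^1$ in total variation with weight $1+x^{-k}$. This justifies the test functions used below: powers $x^j$ with $-k\le j\le p$, their truncations, and bounded functions that are Lipschitz in time. Differential inequalities hold for almost every time.

If $f$ solves (1), so does $t\mapsto D_\ell f_{t_0+\ell^{1-\lambda}t}$.

**Lemma 4.** Let $t_n,t_n'\to\infty$, with $M_0M_2$ bounded along both sequences. Let $1<w<w'$ and $q>q'>0$. Suppose that at each $t_n'$ some interval $[x,wx]$ has mass at least $q$, and that at each $t_n$ every interval $[x,w'x]$ has mass at most $q'$. Then $f$ has no scaling limit.

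*Proof.* Work along the union of the two sequences, and let $X$ have law $f_t/M_0$. Then $M_0X$ has mean one and bounded second moment. So it is uniformly integrable, and its size-biased law is tight in $(0,\infty)$. That law is the mass distribution at scale $1/M_0$.

In case (a), tightness and the nonzero limit force $\ell M_0$ to stay in a compact subset of $(0,\infty)$. The same holds in case (b), where $X/\ell$ converges in law in $(0,\infty)$. Indeed, along a subsequence, $\ell M_0\to\infty$ would give $X/\ell\to0$ in probability, and $\ell M_0\to0$ would give $M_0X\to0$ in probability.

In both cases the mass distribution at scale $\ell$ therefore converges weakly to a probability measure $\mu$ on $(0,\infty)$. The times $t_n'$ give $\mu([x,wx])\ge q$ for some $x$. A slightly larger open interval then has mass greater than $q'$ at $t_n$ for large $n$, a contradiction. ∎

## 3. Proof of Theorem 1

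We show that a narrow peak reproduces itself at twice its size. Merging within a peak reduces its relative variance, as in the near-diagonal models of [2, 9]. Here all sizes interact, so the clusters away from the peak must be controlled as well.

In this section $\epsilon=2^{-\alpha}$, $\alpha$ is large, and the constants $c$, $C$ and $O(\cdot)$ are absolute.

### 3.1. A change of time

Use the time $s=\int_0^tM_{-\alpha}$, and put $J_s=x^{-\alpha}f_s$ and $|J_s|=M_{-\alpha}(f_s)$. Then

$$\partial_sf_s=-J_s+\frac{J_s*J_s}{2|J_s|}.\tag{2}$$

Thus a cluster of size $x$ survives for a time $r$ with probability $e^{-r/x^\alpha}$. Such statements are shorthand for Duhamel's formula. Since $f_s\ge e^{-s/x^\alpha}f_0$, we have $s\to\infty$ as $t\to\infty$.

By Jensen's inequality, $M_0'=-|J_s|/2\le-M_0^{1+\alpha}/2$, so

$$M_0(f_s)\le s^{-1/\alpha}.\tag{3}$$

Define the finite measures

$$\nu=\int_0^\infty J_s\,ds,\qquad \Pi=\int_0^\infty\frac{J_s\otimes J_s}{|J_s|}\,ds .$$

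The measure $\nu$ counts all clusters that ever exist, and $\frac12\Pi$ counts all mergers. Both marginals of $\Pi$ equal $\nu$. Also, $\nu-f_0$ is the image of $\frac12\Pi$ under $(x,y)\mapsto x+y$.

Replacing $f_s$ by $D_\ell f_{\ell^\alpha s}$ preserves (2) and replaces $\nu$ by $D_\ell\nu$. Estimate (3) and the following facts hold for every such rescaling with $\ell\ge1$.

**(F1)** We have $f_s\le\nu$. So at most $sa^{-\alpha}\nu(E)$ clusters with size in $E\subset[a,\infty)$ merge before time $s$. Also, $|J_s|$ is nonincreasing.

**(F2)** For $x\ge1.4$, the mass above $x$ at time $s$ is at most $2s(2/x)^\alpha$. Indeed, a merger that adds to this mass has larger parent $x'>x/2$, and adds at most $2x'$.

**(F3)** Call size $x$ *overdue* at time $s$ if $s>\alpha^2x^\alpha$. For $s\ge10^{-\alpha}$, overdue sizes contribute $O(\epsilon^2)$ to $|J_s|$. Their contribution integrated over these times is also $O(\epsilon^2)$.

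To see this, note that a new cluster in $(0,x]$ needs two parents there. Hence $\partial_sf_s((0,x])\le-\frac12x^{-\alpha}f_s((0,x])$. Using (3) at time $s/2$ gives $f_s((0,x])\le2s^{-1/\alpha}e^{-s/(4x^\alpha)}$. The overdue part of $|J_s|$ is therefore at most $2(\alpha^2+4)e^{-\alpha^2/4}s^{-1-1/\alpha}$.

**(F4)** $\nu([\frac12,\infty))\le C$. By (3), at most $20$ clusters merge after time $10^{-\alpha}$. By (F1), the earlier times account for a fraction at most $5^{-\alpha}$ of $\nu([\frac12,\infty))$.

**(F5)** Let $\nu^\circ\le\nu$ count the clusters of size $x$ that are present initially or are born by time $(0.51x)^\alpha$. Then

$$f_s(dx)\ge e^{-s/x^\alpha}\nu^\circ(dx)\quad\text{for }s\ge(0.51x)^\alpha,\qquad (\nu-\nu^\circ)([\tfrac12,\infty))=O(\epsilon^2).$$

The second claim follows from (F3), because the smaller parent in a later birth is overdue.

### 3.2. The inductive step

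Say that $\nu$ is *peaked* if

$$\int_{[0.7,1.42]}(x-1)^2d\nu\le\epsilon^{0.9},\qquad \int_{[1,1.42]}(x-1)^4d\nu\le\epsilon^{1.1},\qquad \nu([0.51,0.7])\le\epsilon^{1.05}.\tag{4}$$

**Proposition 5.** Suppose $\nu$ is peaked. Then the mass in $I$ at time $0.6^\alpha$ is $1-o(1)$ as $\alpha\to\infty$. At time $8$, each of $I$ and $2I$ has mass at least $c$. Moreover, $D_\ell\nu$ is peaked for some $\ell=2+O(\epsilon^{0.45})$.

*Proof.* Put $G=[0.7,1+2/\alpha]$, $V=(1+1/\alpha,1.42]$ and $H=(1.42,1.98]$. By (4),

$$\nu([0.7,1.42]\setminus I)\le\alpha^2\epsilon^{0.9},\qquad\nu(V)\le\alpha^4\epsilon^{1.1}.$$

**Step 1: bounds on $\Pi$.** At time $s_0=0.6^\alpha$, all sizes below $0.51$ are overdue. By (F1)–(F3) and (4), the mass outside $I$ is $o(1)$. In particular $\nu^\circ(I)\ge1/2$. For $s\ge s_0$,

$$|J_s|\le|J_{s_0}|\le O(\epsilon^2)+0.51^{-\alpha}\epsilon^{1.05}+0.7^{-\alpha}\alpha^2\epsilon^{0.9}+C\le C.$$

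For $x\in G$, the time interval $[x^\alpha/2,x^\alpha]$ lies in $[s_0,8]$. On it, (F5) gives $J_s(dx)\ge cx^{-\alpha}\nu^\circ(dx)$, and $J_s\ge c\nu^\circ$ on $I$. Integrating over this interval gives

$$\Pi\ge c\,\nu^\circ\otimes\nu^\circ\quad\text{on }G\times I,\tag{5}$$

using only times up to $8$.

So at least $c$ clusters are born in $2I$ by time $8$, and a fixed fraction of them survive until time $2^\alpha$. Together with (F5), this proves the claim about time $8$. By monotonicity it also gives $|J_s|\ge c\epsilon$ for $s\le2^\alpha$. After time $2^\alpha$, all sizes up to $1.98$ are overdue. Hence, for $E\subset[a,1.98]$ and any $E'$,

$$\Pi(E\times E')\le C\epsilon^{-1}a^{-\alpha}\nu(E)\nu(E')+O(\epsilon^2).\tag{6}$$

**Step 2: mergers with $y\le x$ and $x+y\in[1.39,2.85]$.** Discard those that occur by time $(0.45x)^\alpha$, and then those in which $y$ is overdue. By (F1), (F3) and (F4), this discards $O(0.45^\alpha)=O(\epsilon^{1.15})$ mergers.

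The others satisfy $(0.45x)^\alpha<s\le\alpha^2y^\alpha$. Thus $y\ge0.44x$ and $x\le1.98$. There are three types.

*Type 1: $y<0.7$ and $x\le1.42$.* At most $\epsilon^{1.05}$ of these have $y\ge0.51$. If $y<0.51$, then $x>0.88$ and $s\le\alpha^2\,0.51^\alpha$. Splitting at $x=0.99$, (F1) bounds the number of such mergers by

$$C\alpha^2(0.51/0.99)^\alpha+C\alpha^2(0.51/0.88)^\alpha\epsilon^{0.9}=O(\epsilon^{0.95}).$$

A Type 1 merger with $x+y>1.99$ has $x>1.29$. There are at most $\alpha^2(0.7/1.29)^\alpha\nu(V)=O(\epsilon^{1.15})$ of those.

*Type 2: $x,y\in[0.7,1.42]$.* These are treated in Steps 3 and 4.

*Type 3: $x\in H$.* Here $x+y>2$. So a cluster in $H$ comes from a discarded merger, from Type 1, or from Type 2 with $y\le0.99$. Consequently $\nu(H)\le C\epsilon^{0.9}$.

By (F1), at most $3\alpha^2\,1.42^{-\alpha}\nu(H)$ mergers of Type 3 have $y\le1+1/\alpha$. By (6), at most $C\epsilon^{-1}1.42^{-\alpha}\epsilon^{1.8}$ have $y\in V\cup H$. Since $1.42>\sqrt2$, there are $O(\epsilon^{1.3})$ mergers of Type 3.

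**Step 3: the second moment.** Write $e=x-1$. Let $P$ be the restriction of $\nu$ to $[0.7,1.42]$, and $\Pi_2$ the restriction of $\Pi$ to $[0.7,1.42]^2$. Let $\bar e=O(\epsilon^{0.45})$ be the mean of $e$ under the normalization of $P$. Put

$$\ell=2(1+\bar e),\qquad \mathcal V=\int(e-\bar e)^2dP\le\epsilon^{0.9}.$$

Then $\ell\,[0.7,1.42]\subset[1.39,2.85]$.

For each $e_2$ we have $\int(e_1-e_2)^2P(de_1)\ge\mathcal V$. Replacing $P$ by $\nu^\circ|_G$ loses $O(\epsilon)$. So (5) gives $\int(e_1-e_2)^2d\Pi_2\ge c\mathcal V-O(\epsilon)$, and

$$\int\Big(\frac{e_1+e_2}2-\bar e\Big)^2d\Pi_2\le\mathcal V-\frac14\int(e_1-e_2)^2d\Pi_2\le(1-c)\epsilon^{0.9}.$$

Up to a factor $1+o(1)$, the left side is the contribution of Type 2 to the first integral in (4) for $D_\ell\nu$. The other mergers contribute $O(\epsilon^{0.95})$. This proves the first condition.

**Step 4: the one-sided fourth moment.** Put $u_i=(e_i)_+$. Convexity and $(3/4)^4<3/8$ give

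$$\Big(\frac{u_1+u_2}2\Big)^4\le\frac{u_1^4}2\Big(\frac34+\frac14\mathbf 1_{u_2>u_1/2}\Big)+\frac{u_2^4}2\Big(\frac34+\frac14\mathbf 1_{u_1>u_2/2}\Big).$$

We bound $\int u_1^4\mathbf 1_{u_2>u_1/2}\,d\Pi_2$ on three ranges.

- The range $u_1\le\epsilon^{0.3}$ contributes $O(\epsilon^{1.2})$.
- The range $u_1>2/\alpha$ contributes at most $\Pi(V\times V)=O(\alpha^8\epsilon^{1.2})$, by (6).
- In between, use $P(e>\epsilon^{0.3}/2)\le4\epsilon^{0.3}$ and (5). They give $\Pi_2(dx\times\{u_2>u_1/2\})\le\nu(dx)-c\nu^\circ(dx)$. This range contributes at most $(1-c)\epsilon^{1.1}+O(\epsilon^2)$.

Hence $\int((u_1+u_2)/2)^4d\Pi_2\le(1-c)\epsilon^{1.1}$, with a smaller $c$. Recentring by $\bar e$ changes the $L^4(\Pi_2)$ norm by $O(\epsilon^{0.45})=o(\epsilon^{1.1/4})$. The other mergers with $x+y\ge\ell$ contribute $O(\epsilon^{1.15})$. This proves the second condition.

The third condition follows from $\ell\,[0.51,0.7]\subset V$. ∎

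For the data of Theorem 1, $\nu=f_0$ on $(0,1.42]$, so $\nu$ is peaked. Iterating Proposition 5 gives the sizes $\ell_n$, with $\ell_0=1$. Let $t_n'$ and $t_n$ correspond to $s=(0.6\ell_n)^\alpha$ and $s=8\ell_n^\alpha$. By (3) and (F2), $M_0M_2$ is bounded at these times. Lemma 4, with $w=1.1$ and $w'=1.5$, completes the proof. ∎

## 4. Proof of Theorem 2

Here is the idea. A cluster more than about $Y$ times the typical size grows superlinearly, as in instantaneous gelation [4]. Its runaway stops at relative size about $S$, where we call it a *giant*. Giants accumulate until they absorb all other clusters, and the process restarts at their scale. A related sweeping mechanism was observed numerically, with a source and a sink, in [1].

The main difficulty is to show that clusters do not accumulate near the unstable critical size, which would fill the gap between the two populations.

### 4.1. Conventions and basic bounds

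Put

$$\delta=\frac{\gamma}{4(1+|\lambda|)},\qquad L=Y^\delta,\qquad \varsigma=1+\gamma+\frac{7\gamma}{1-\lambda},\qquad p=\Big\lceil\frac{(k+2)\varsigma+1}{\delta}\Big\rceil,\qquad a=b-\lambda .$$

Then $S\asymp Y^\varsigma$, $S\le Y^\varsigma$, $p\ge\max(40,2-\lambda)$, and

$$L\le Y^{1/4},\qquad RL\log Y=o(S),\qquad YL^{-p}\le S^{-k-2},\qquad S\le Y^{p/4}.\tag{7}$$

Constants $c_*,C_*$ depend only on $\lambda,b,\gamma,\Gamma$. Constants $c,C$, and those in $\asymp$, may also depend on $B$. No constant depends on $Y$. We take $Y$ large, and $o(1)$ is uniform as $Y\to\infty$. Let

$$\mathcal G(B)=\{f:\ M_1=1,\ M_{-k}+M_p\le B\}.$$

We write the right side of (1) as an integral over $y\le x$, giving the diagonal weight $\frac12$. For $y\le x$, (H1) implies

$$K\le\Gamma\big(x^by^{-a}+Y^{-7}x^8y^{-k}\big),\qquad K\le\Gamma Ax^\lambda,\tag{8}$$

$$K\ge\Gamma^{-1}Ax^\lambda\quad\text{if }x\ge Ry,\qquad\qquad K\le C_*R^{\lambda-1}x\quad\text{if }y\ge S/8.\tag{9}$$

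The last bound uses $K(\rho,1)\le2\Gamma AR^{\lambda-1}\rho$.

Let $U=M_p^{(1-\lambda)/(p-1)}$, and let $m(t)$ be the mass in $(0,S/8]$. We have $\Delta x^p\le C_*x^{p-1}y$, and $M_{p-1+\lambda}\le M_p/U$ by Jensen's inequality. So (8) and (9) give

$$U'\le C_*A\qquad\text{and}\qquad U'\le C_*\big(Am+R^{\lambda-1}U\big).\tag{10}$$

Introduce $\theta=(1+(1-\lambda)t)^{1/(1-\lambda)}$, $\tau=\log\theta$ and $g_\tau=D_\theta f_t$. Then

$$\frac d{d\tau}\langle g,\psi\rangle=\langle g,\psi-x\psi'\rangle+\iint_{y\le x}K\,\Delta\psi\;g(dx)g(dy),\tag{11}$$

where $\psi'$ is the left derivative at a corner.

**Lemma 6.** If $f_0\in\mathcal G(B)$, then $M_p(g_\tau)\le C_*S^{p-1}$ and $M_{1-a}(g_\tau)\le C$ for all $\tau\ge0$.

*Proof.* The first bound follows from (10). The second is a standard dyadic estimate. Put $j=1-a\in(\lambda,1)$ and $n_i=g([2^i,2^{i+1}))$. We have $\Delta x^j\le0$ everywhere, and $K\Delta x^j\le-c2^{i(\lambda+j)}$ when $x,y\in[2^i,2^{i+1})$. By Cauchy–Schwarz and $j>\lambda$,

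$$M_j\le1+C\sum_{i<0}2^{ij}n_i\le1+C\Big(\sum_i2^{i(\lambda+j)}n_i^2\Big)^{1/2}.$$

Thus $M_j'\le aM_j-c(M_j-1)_+^2$, which gives the bound. ∎

**Lemma 7.** Let $\chi\ge0$ be nonincreasing and equal to $1$ on $(0,L]$. Put $Q(t)=\langle f_t,\min(x,L)^p\chi\rangle$. If $M_{-k}(f_0)\le C$ and $Q(0)\le CY^{1/2}$, then $Q(t)\le Y$ for $t\le\log^2Y$.

*Proof.* This test function satisfies $\Delta\psi\le Cx^{p-1}y\mathbf 1_{x\le L}$. Since $M_{-k}$ is nonincreasing, (8) gives

$$Q'\le C\int_{x\le L}\big(x^{p-1+b}+(L/Y)^7x^p\big)f(dx)\le\frac{CQ}{\log^2Y}+(\log Y)^C .$$

For the last step, split the integral at $x^{1-b}=\log^2Y$ and use $M_1=1$. Now apply Gronwall's inequality. ∎

### 4.2. The accumulation of giants

Let $f_0\in\mathcal G(B)$. Fix a continuous nonincreasing $\chi$ that equals $1$ on $(0,S/8]$ and $0$ on $[S/4,\infty)$. Define

$$Q(\tau)=\langle g_\tau,\min(x,L)^p\chi\rangle,\qquad \mathcal M(\tau)=\langle g_\tau,x(1-\chi)\rangle .$$

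Let $T$ be the supremum of the times up to which

$$Q\le Y,\qquad M_{-k}(g)\le Y,\qquad\mathcal M\le\tfrac12 .\tag{12}$$

These three quantities are continuous, and the inequalities are strict at $\tau=0$.

**Proposition 8.** Up to time $T$ we have $M_{-k}(g)\le C$, $\int_{x\le L}x^2g(dx)\le C$ and $Q\le CY^{1/2}$. Moreover $T<\infty$, and so $\mathcal M(T)=\frac12$.

*Proof.* All estimates are for $\tau\le T$. By (7) and (12),

$$g([L,S/8])\le S^{-k-2},\qquad g([L,\infty))\le9/S,\tag{13}$$

and the mass in $(0,L)$ is at least $\frac12-o(1)$.

**Step 1: the clusters below $L$.** Put $P=\langle g,\min(x,L)^2\rangle$. This test function has $\Delta\psi\le2xy\mathbf 1_{x\le L}$. Jensen's inequality gives $\int_{x\le L}x^{1+b}g\le P^b$. So (8), (11)–(13) and Lemma 6 yield

$$P'\le-P+18L^2/S+CP^b+C(L/Y)^7YP .$$

Since $(L/Y)^7Y=o(1)$, we get $P\le C$. Together with $M_{1-a}\le C$, this gives a constant $d$ such that

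$$\text{the mass in }[1/d,d]\text{ is at least }0.49.\tag{14}$$

For $y<1/d$ it follows that $\int_{x>y}K(x,y)g(dx)\ge c\min(y^{-a},A)$. This exceeds $k+2$ when $y$ is below a small constant. Since $\Delta x^{-k}\le-y^{-k}$, equation (11) gives $M_{-k}'\le-M_{-k}+C$. Hence $M_{-k}\le C$.

**Step 2: drift and variance.** Define

$$v(\tau,x)=\int_{y\le\min(x,L)}K(x,y)\,\frac yx\,g(dy),\qquad W(\tau,x)=\int_{y\le\min(x,L)}K(x,y)\,\frac{y^2}{x^2}\,g(dy).$$

Step 1 and (H1) give

$$v,\ xW\le C\big(x^{b-1}+(x/Y)^7\big)\quad\text{for }x>0,\tag{15}$$

$$v,\ xW\ge c\min\{(x/Y)^7,(S/x)^{1-\lambda}\}\quad\text{for }x\ge L.\tag{16}$$

By (9), (14) and the definition of $S$,

$$v\ge4\quad\text{on }[RL,S].\tag{17}$$

For $x>L$, (H2) bounds $|x\partial_x\log v|$ and $|x\partial_x\log W|$ by $\Gamma+2$.

Now let $x/Y$ lie in a fixed compact subset of $(0,\infty)$, so that $v\asymp1$. Consider the sizes $y$ with $x/y\notin[Y/\log Y,Y\log Y]$. They satisfy $y\le C/\log Y$ or $y\ge c\log Y$. By (8) and $M_{-k}+M_1\le C$, they contribute $o(1)$ to $v$. So (H2) gives

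$$x\partial_x\log v\ge6-o(1)\ge11/2\tag{18}$$

on any such range of $x$.

**Step 3: a test function that follows the critical size.** Fix a finite $T_1\le T$. Solve backward in time, in the Carathéodory sense,

$$\xi'=(v(\tau,\xi)-1)\,\xi,\qquad\xi(T_1)=Y .$$

By (15) and (16), there is a constant $C_1$ such that $v<1$ near $Y/C_1$ and $v>1$ near $C_1Y$. So $\xi\asymp Y$ on $[0,T_1]$. Put $\beta=v(\tau,\xi)\asymp1$, and note that $W(\tau,\xi)\asymp1/Y$.

Next solve backward

$$(\sigma^2)'=10\beta\sigma^2-4W(\tau,\xi),\qquad\sigma^2(T_1)=1/Y .$$

Variation of constants gives $\sigma^2\asymp1/Y$. With $\kappa=W(\tau,\xi)/\sigma^2\asymp1$, we have $\sigma'/\sigma=5\beta-2\kappa$.

Let $z=\log(x/\xi)$, and define

$$w(z)=\begin{cases}\sinh z,&z\ge0,\\ p^{-1}\sinh(pz),&z\le0,\end{cases}\qquad h=(\sigma^2+w^2)^{-1/2},\qquad\zeta=\frac{w^2}{\sigma^2+w^2}.$$

Our test function is

$$\Psi(\tau,x)=\frac\xi Y\,(\sigma\sqrt Y)^{3/4}\,h\,e^{-\eta x},\qquad\eta=\frac{2p\log Y}S .$$

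The factors in front of $h$ are $\asymp1$. With $h_0=\min\{(x/Y)^p,Y/x\}$,

$$ch_0\le h\le CY^{1/2}h_0,\qquad\text{and}\qquad h\le Ch_0\ \text{ if }|z|\ge1.\tag{19}$$

Dropping the term $-\Psi(y)$ from $\Delta\Psi$ gives $\frac d{d\tau}\langle g,\Psi\rangle\le\langle g,\mathcal T\Psi+\mathcal L\Psi\rangle$, where

$$\mathcal T\Psi=\partial_\tau\Psi+\Psi-x\partial_x\Psi,\qquad\mathcal L\Psi=\int_{y\le x}K(x,y)\,[\Psi(x+y)-\Psi(x)]\,g(dy).$$

Since $\partial_z\log h=-\zeta w'/w$, direct differentiation gives

$$\frac{\mathcal T\Psi}\Psi=\beta+\Big(\zeta-\frac14\Big)(5\beta-2\kappa)+\beta\zeta\frac{w'}w+\eta x.\tag{20}$$

**Step 4: the Lyapunov inequality.** We claim that

$$\mathcal T\Psi+\mathcal L\Psi\le-c\Psi+CY^{-p}x\qquad\text{for all }x>0.\tag{21}$$

First consider partners $y>L$ in $\mathcal L\Psi$. If $x\ge\xi$, their contribution is nonpositive, because $\Psi$ decreases on $[\xi,\infty)$. If $x<\xi$, then $K\le CY$ and $\Psi(x+y)\le CY^{1/2}\Psi(x)$. By (13), their contribution is then at most $o(1)\Psi$.

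It therefore suffices to prove (21) with $\mathcal L$ restricted to $y\le L$. Let $Z\ge2$ be a large constant, chosen in regions (i) and (iii). For $|z|\ge Z$ we have $\zeta=1-o(1)$.

*(i) The region $z\le-Z$.* Here $w'/w\le-p$ and $\eta x=o(1)$. So (20) gives $\mathcal T\Psi\le-2\beta\Psi$.

On $z\le-1$ we have $\partial_z\log h\le2p$. Hence $\Psi(x+y)-\Psi(x)\le C\Psi(x)y/x$ for $y\le x$. By (15),

$$\mathcal L\Psi\le Cv\Psi\le C(x^{b-1}+e^{-7Z})\Psi,$$

with $C$ independent of $Z$. Choose $Z$ so that $Ce^{-7Z}\le\beta$. The term $Cx^{b-1}$ exceeds $\beta/2$ only for bounded $x$. For such $x$, (19) gives $x^{b-1}\Psi\le CY^{-p}x$. This proves (21) here.

*(ii) The region $|z|\le Z$.* We first show that

$$(v-\beta)\,w'/w\ge5\beta\qquad\text{for }z\ne0.\tag{22}$$

For $z>0$, (18) gives $v-\beta\ge5\beta z$, and $w'/w\ge1/z$. For $z=-u<0$, (18) bounds the left side of (22) below by

$$\beta(1-e^{-11u/2})\max(p,1/u)\ge\beta p\,(1-e^{-11/(2p)})\ge5\beta,$$

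because $p\ge40$.

A jump changes $z$ by $\log(1+y/x)=O(L/Y)=o(\sigma)$. On $|z|\le Z+1$, the function $h$ is $C^2$ in $z$ with Lipschitz second derivative, and $|\partial_z^jh|\le C\sigma^{-j}h$ for $j\le3$. Also $W\le C\sigma^2$, and $e^{-\eta x}$ is decreasing. Taylor's formula gives

$$\frac{\mathcal L\Psi}\Psi\le v\,\frac{h_z}h+\frac W2\,\frac{h_{zz}}h+o(1).$$

Since $ww''\ge0$,

$$\frac{h_{zz}}h\le\frac{w'^2}{\sigma^2}(1-\zeta)(3\zeta-1).$$

If $|z|\le Y^{-1/4}$, then $Ww'^2/\sigma^2=\kappa+o(1)$. Otherwise $Ww'^2/\sigma^2$ is bounded and $1-\zeta=o(1)$. In both cases,

$$\frac{\mathcal L\Psi}\Psi\le-v\zeta\frac{w'}w+\frac\kappa2(1-\zeta)(3\zeta-1)+o(1).$$

Adding (20) and using (22),

$$\begin{aligned}\frac{\mathcal T\Psi+\mathcal L\Psi}\Psi&\le\beta+\Big(\zeta-\frac14\Big)(5\beta-2\kappa)-5\beta\zeta+\frac\kappa2(1-\zeta)(3\zeta-1)+o(1)\\&=-\frac\beta4-\frac32\kappa\zeta^2+o(1).\end{aligned}$$

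This proves (21) here.

*(iii) The region $z\ge Z$, $x\le S$.* For $z\ge Z$ we have $-\partial_z\log h\in[\frac12,2]$. So $\mathcal T\Psi\le(7\beta+\eta x)\Psi$. Since $y/x$ and $\eta y$ are $o(1)$,

$$\frac{\Psi(x+y)}{\Psi(x)}\le1-\frac y{4x}-\frac{\eta y}2 .$$

Therefore

$$\frac{\mathcal T\Psi+\mathcal L\Psi}\Psi\le7\beta-\frac v4-\eta x\Big(\frac v2-1\Big).$$

If $x\le S/\sqrt{\log Y}$, then (16) gives $v\ge\max(2,32\beta)$ once $Z$ is large. For larger $x$, (17) gives $v\ge4$, and $\eta x\ge\sqrt{\log Y}$. In both cases the right side is at most $-\beta$.

*(iv) The region $x>S$.* Here $\mathcal L\Psi\le0$, and $\mathcal T\Psi\le C(1+\eta x)e^{-\eta x}\le CY^{-p}$.

This proves (21). By (19), $\langle g_0,\Psi\rangle\le CY^{1/2-p}$. Since $M_1=1$, (21) then gives $\langle g_\tau,\Psi\rangle\le CY^{1/2-p}$ on $[0,T_1]$.

For $x\le Y$ we have $\Psi\ge c(x/Y)^p$. For $Y\le x\le S/4$, (7) gives $\Psi\ge c(Y/S)Y^{-p/2}\ge c(L/Y)^p$. Hence

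$$Q\le CY^p\langle g,\Psi\rangle\le CY^{1/2},$$

with $C$ independent of $T_1$.

**Step 5: $T$ is finite.** Put $\phi=(1-S/(4x))_+$ and $\Phi=\langle g,\phi\rangle\le4/S$. We estimate the terms of (11).

- By (9), the loss term $\iint_{y\le x}K\phi(y)\,g(dx)g(dy)$ is $o(1)\Phi$.
- For $S/4<x\le S$ and $y\le L$, we have $\phi(x+y)-\phi(x)\ge\frac12y\phi'(x)$. By (17), this gain outweighs the transport term $-x\phi'$.
- For $x>S$, we have $x\phi'\le\phi/3$.

Since $\phi$ is nondecreasing, all other gains are nonnegative. Thus $\Phi'\ge\Phi/2$ up to time $T$.

Also $\Phi(\tau)>0$ for $\tau>0$. Indeed, let $E\subset(0,\infty)$ be a compact interval with $f_0(E)>0$, and put $n_i(t)=f_t(2^iE)$. Then $n_0'\ge-C_0n_0$ and $n_i'\ge c_in_{i-1}^2-C_in_i$, with positive constants depending on $K$, $E$ and $i$. So every $n_i(t)$ is positive for $t>0$.

Since $\Phi$ is bounded, $T<\infty$. The first two inequalities in (12) are strict at $T$, so $\mathcal M(T)=\frac12$. ∎

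### 4.3. The giants absorb the other clusters

**Proposition 9.** Let $u$ solve (1) with $u_0=g_T$. Then $D_Su_{\log^2Y}\in\mathcal G(B_*)$, where $B_*$ depends only on $\lambda,b,\gamma,\Gamma$.

*Proof.* Let $t\le\log^2Y$. By Proposition 8, Lemma 7 and (7),

$$u_t([L,S/8])\le S^{-k-2}.\tag{23}$$

Put $n(t)=u_t((S/8,\infty))$. Hölder's inequality gives $\frac12\le n(0)^{1-1/p}M_p(u_0)^{1/p}$. So $n(0)\ge c_*/S$, by Lemma 6. By (9), $n'\ge-C_*R^{\lambda-1}n$. Therefore $n(t)\ge c_*/S$ throughout.

Since $M_1=1$, at most $n/2$ clusters are larger than $2/n$. So at least $c_*/S$ clusters lie in $(S/8,C_*S]$. For $y\le L$, (9) now gives

$$\int_{x>S/8}K(x,y)\,u_t(dx)\ge c_*AS^{\lambda-1}\ge c_* .$$

For $j\in\{1,-k\}$, take $\psi=x^j\mathbf 1_{x\le L}$. Then $\Delta\psi\le0$ always, and $\Delta\psi=-\psi(y)$ when $x>L$. Hence

$$\int_{x\le L}x^ju_t(dx)\le e^{-c_*t}M_j(u_0).\tag{24}$$

By (23) and (24), $m(t)\le e^{-c_*t}+S^{-k-1}$, so $\int_0^{\log^2Y}m\,dt\le C_*$. The second inequality in (10) and Lemma 6 then give $M_p(u_t)\le C_*S^{p-1}$. Finally, at $t=\log^2Y$,

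$$M_{-k}(u_t)\le Ce^{-c_*\log^2Y}+S^{-k-2}+(8/S)^{k+1}\le C_*S^{-k-1}$$

for large $Y$. Since $M_j(D_Su)=S^{1-j}M_j(u)$, the claim follows. ∎

### 4.4. Iteration

The constant $B_*$ does not depend on $B$. So we may assume $B\ge B_*$, fix $Y$ large, and repeat Propositions 8 and 9 indefinitely.

Start with $a_0=0$ and $\ell_0=1$. Suppose $D_{\ell_n}f_{a_n}\in\mathcal G(B)$. Apply Proposition 8 to this datum, and let $t^*$ be the unscaled time corresponding to $T$. Put

$$t_n=a_n+\ell_n^{1-\lambda}t^*,\qquad s_n=\ell_n\theta(t^*),\qquad a_{n+1}=t_n'=t_n+s_n^{1-\lambda}\log^2Y,\qquad\ell_{n+1}=Ss_n .$$

By Proposition 9, $D_{\ell_{n+1}}f_{a_{n+1}}\in\mathcal G(B)$.

We have $t^*\ge1$. Otherwise the bound $n(0)\ge c_*/S$ would give at least $c/S$ clusters above $L$ at time $t^*$. But Lemma 7 with $\chi\equiv1$ allows at most $S^{-k-2}$. It follows that $s_n^{1-\lambda}\le(2-\lambda)t_n$.

If $(1-\lambda)a_n\le\ell_n^{1-\lambda}$, then $(1-\lambda)t_n\le s_n^{1-\lambda}$, and so $(1-\lambda)a_{n+1}\le\ell_{n+1}^{1-\lambda}$. By induction, these inequalities hold for all $n$.

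Assertion 1 of Theorem 2 follows from (14), $\mathcal M(T)=\frac12$ and Lemma 6. Assertion 2 follows from Proposition 9.

Assertion 1 gives $M_0(f_{t_n})\ge c/s_n$, and Proposition 9 gives $M_0(f_{t_n'})\le C/(Ss_n)$. This proves assertion 3.

The same moment bounds show that $M_0M_2\le CS$ along both sequences. An interval $[x,2C^2x]$ cannot meet both $I(s_n)$ and $I(Ss_n)$. So Lemma 4 applies with $w=C^2$, $w'=2C^2$, $q=0.99$ and $q'=0.51$. ∎

## 5. Proof of Corollary 3

Put $u=(x+y)^2/(xy)$ and

$$K_Y(x,y)=(x+y)^\lambda\left(\frac1{u^{b-\lambda}+Y^{-7}u^{8-\lambda}}+\frac1A\right)^{-1}.$$

This kernel is real-analytic. It satisfies (H1) and the first part of (H2), with $\Gamma$ independent of $Y$. On $[Y/\log Y,Y\log Y]$, the term $Y^{-7}u^{8-\lambda}$ is much larger than $u^{b-\lambda}$ and much smaller than $A$. So $\rho\,\partial_\rho\log K_Y(\rho,1)\to8$ uniformly there, and $K_Y\in\mathcal K_Y$ for large $Y$.

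**Part 1.** Join $K^\flat$ to $K_Y$ by a fixed smooth cutoff on the size ratios $[\rho_0,2\rho_0]$. This only changes $\Gamma$, by an amount independent of $Y$. Apply Theorem 2.

**Part 2.** Take $\lambda=0$, $b=\frac12$, $1+7\gamma\le\beta$ and $K=2+\varepsilon'K_Y$. Then $K\in\mathcal K_Y$, with $\Gamma$ depending on $\varepsilon'$ but not on $Y$. For $1\le\rho\le R$ we have $Y^{-7}\rho^8\le\rho^{1+7\gamma}$, and in particular $A\le R^{1+7\gamma}$. Hence $K_Y(\rho,1)\le C\rho^\beta$ for all $\rho\ge1$, with an absolute constant $C$. Choose $\varepsilon'=\varepsilon/C$, and then $Y$ large.

**Part 3.** Fix the kernel and put $f^{(n)}_t=D_{s_n}f_{s_n^{1-\lambda}t}$. By Lemma 6, the mass distributions $xf_t^{(n)}$ are tight in $(0,\infty)$, locally uniformly in $t>0$.

For $\psi\in C_c^1(0,\infty)$, the function $K\Delta\psi/(xy)$ is bounded and continuous. By Arzelà–Ascoli, a subsequence converges to a unit-mass solution $f^\infty$ of (1) on $t>0$.

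Lemma 6 bounds $M_p(f_t^\infty)$ by a multiple of $t^{(p-1)/(1-\lambda)}$. Hence $xf_t^\infty\to\delta_0$ as $t\downarrow0$. Along a further subsequence, assertions 1 and 2 of Theorem 2 pass to the limit at two positive times. So $f^\infty$ is not self-similar.

The set of $\ell$ with $D_\ell f^\infty_{\ell^{1-\lambda}t}=f^\infty_t$ for all $t$ is therefore a proper closed subgroup of $(0,\infty)$, and hence is discrete. The rescalings of $f^\infty$ give a continuum of distinct solutions. ∎
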